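\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Local topology of a singular minimal hypersurface]{On the local topology and the fundamental group of a singular minimal hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable minimal hypersurfaces in the Schoen--Simon class, and almost minimizing boundaries, are locally simply connected at every singular point, in every dimension. This covers area-minimizing hypersurfaces, min-max hypersurfaces and boundaries of isoperimetric regions, and it requires no assumption on the tangent cones. It follows that these spaces have simply connected universal covers and, when compact, finitely presented fundamental groups. The theorem is sharp: it fails for $\pi_2$, and it fails in higher codimension.
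\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Minimal hypersurfaces enter geometry largely through their topology. In dimension $n\ge7$, however, the hypersurfaces produced by variational methods may be singular. Regularity theory bounds the size of the singular set, but it says little about the hypersurface as a topological space near that set.

After connectedness, the first thing to ask is whether small loops are contractible. Could an area-minimizing hypersurface carry essential loops which shrink to a point, as the Hawaiian earring does? If so, it would have no simply connected cover and its fundamental group would be uncountable. One would like to contract loops along the rays of a tangent cone, and two obstacles appear:
\begin{enumerate}
\item The hypersurface resembles the cone topologically only away from the singular set of the cone. Near that set it can carry topology at smaller scales, which the cone does not record.
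\item An induction on the dimension of the singular strata would call for contractibility at a uniform scale, and this is false. The Hardt--Simon minimizers \cite{HS} diffeomorphic to $S^1\times\R^{n-1}$ have essential loops, which become arbitrarily short after rescaling.
\end{enumerate}
In this paper we overcome both obstacles and show that small loops are always contractible.

\subsection{Singular minimal hypersurfaces}
Let $N^{n+1}$ be a smooth Riemannian manifold without boundary and let $\Sigma\subset N$ be closed. We write $\reg\Sigma$ for the set of points near which $\Sigma$ is an embedded $C^1$ hypersurface, and $\sing\Sigma=\Sigma\setminus\reg\Sigma$. We consider two classes.
\begin{itemize}
\item[(S)] \emph{Locally stable minimal hypersurfaces.} The set $\Sigma$ is the support of a stationary integral $n$-varifold, $\HH^{n-2}(\sing\Sigma)=0$, and each point of $\Sigma$ has a neighborhood in which $\reg\Sigma$ is stable.
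\item[(A)] \emph{Almost minimizing boundaries.} The set $\Sigma=\partial E$ is the support of the perimeter measure of an open set $E$ of locally finite perimeter. Near each point there are $\Lambda,\alpha>0$ such that
\[
P(E;B_r(x))\le P(F;B_r(x))+\Lambda r^{n+\alpha}\qquad\text{whenever } E\triangle F\Subset B_r(x).
\]
\end{itemize}
Class (S) contains the area-minimizing hypersurfaces and the Almgren--Pitts min-max hypersurfaces; its stability condition holds whenever the Morse index is finite. Class (A) contains the boundaries of isoperimetric regions. In both classes $\dim\sing\Sigma\le n-7$, see \cite{SS,Tam}, so we assume $n\ge7$ throughout.

Let us review what is known about the topology. If a tangent cone of a minimal hypersurface has multiplicity one and a smooth link, then Simon's uniqueness theorem \cite{Si83} makes the hypersurface a topological cone near that point. Under area and index bounds, Song \cite{Song} bounded the Betti numbers for $n\le6$, and Edelen \cite{Ed} obtained finiteness theorems for $n=7$. At general singular points, the results we are aware of concern connectedness: those of Bombieri--Giusti \cite{BG} for minimizers, of Ilmanen \cite{Il} for stationary hypersurfaces, and the quantitative versions of Lohkamp \cite{Lo}. In the opposite direction, Simon \cite{Si23} showed that any closed subset of $\R^{n-7}$ is the singular set of a stable minimal hypersurface for some smooth metric; see \cite{Liu26} for the area-minimizing case. One therefore cannot expect a triangulation or a conical structure.

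\subsection{Main results}
We call a space \emph{locally simply connected} if it is locally path connected and each neighborhood $V$ of a point contains a smaller one all of whose loops are contractible in $V$.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be of class {\rm(S)} or {\rm(A)}. Then $\Sigma$ is locally simply connected. More precisely, for every $p\in\Sigma$ and $\delta>0$ there is $r_0>0$ such that, for all $r\le r_0$, every loop in $\Sigma\cap B_r(p)$ is contractible in $\Sigma\cap B_{(1+\delta)r}(p)$.
\end{theorem}

The proof replaces uniform contractibility by a statement which does hold uniformly: a loop in the regular part can be moved, inside the regular part, to the region where the curvature is controlled (Theorems \ref{thm:push} and \ref{thm:thicken}). In that region the tangent cone is an accurate model. We can thus halve the distance of the loop from $p$, and repeat. The uniform statement comes from a pointwise estimate for an equivariant harmonic map into a Hilbert space.

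Our first application concerns the fundamental group.

\begin{corollary}\label{cor:pi1}
Let $\Sigma$ be connected and of class {\rm(S)} or {\rm(A)}. Then $\Sigma$ has a simply connected universal cover, and $\pi_1(\reg\Sigma)\to\pi_1(\Sigma)$ is onto. If $\Sigma$ is compact, then $\pi_1(\Sigma)$ is finitely presented.
\end{corollary}

The second passes from a boundary to the region that it encloses.

\begin{corollary}\label{cor:iso}
If $\partial E$ is of class {\rm(A)}, then $\overline E$ is locally simply connected. In particular, each component of a closed isoperimetric region in a closed manifold has finitely presented fundamental group.
\end{corollary}

The third shows that a multiplicity one limit of simply connected hypersurfaces is simply connected, whatever singularities form. The convergence is the one given by the Schoen--Simon compactness theorem, see Definition \ref{def:conv}.

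\begin{corollary}\label{cor:limit}
Let $N$ be closed and let $\Sigma$ be connected and of class {\rm(S)} or {\rm(A)}. Suppose that path connected closed sets $\Sigma_i$ converge to $\Sigma$ with at most $m$ sheets. Then, for large $i$, there is a homomorphism $\pi_1(\Sigma_i)\to\pi_1(\Sigma)$ whose image has index at most $m$.
\end{corollary}

Theorem \ref{thm:main} extends neither to $2$-spheres nor to higher codimension. We explain in Section \ref{ss:sharp} how this follows from examples of Simon and Liu.

\begin{remark}[Open problems]
We do not know whether $\pi_1(\reg\Sigma)$ is finitely presented when $\Sigma$ is compact. Nor do we know whether hypersurfaces of class (S) are locally contractible when the ambient metric is real analytic.
\end{remark}

Section 2 collects the facts we need from regularity theory and topology. Section 3 contains the analytic part of the proof, which takes place in Euclidean space. In Section 4 we transfer it to the classes (S) and (A), and prove Theorem \ref{thm:main} and its corollaries.

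\section{Preliminaries}

Balls $B_r(x)$ are open ambient balls, $B_r=B_r(0)$, and $\mu=\HH^n$. The letters $C$ and $c$ stand for positive constants which depend only on $n$ and on the area bound $\Theta$ below.

\subsection{Entire stable hypersurfaces and blow-ups}
Let $\MM(\Theta)$ be the class of nonempty closed sets $H\subset\R^{n+1}$ such that $\reg H$ is a smooth stable minimal hypersurface which is dense in $H$, $\HH^{n-2}(\sing H)=0$, and
\[
\mu(H\cap B_r(x))\le\Theta r^n\qquad\text{for all }x\in\R^{n+1},\ r>0.
\]
The complement of $\sing H$ is simply connected, so $\reg H$ is two-sided. For Lipschitz functions $\varphi$ with compact support in $\reg H$, we have the stability inequality and the Michael--Simon inequality \cite{MS}:
\begin{equation}\label{eq:stab}
\int|A|^2\varphi^2\le\int|\nabla\varphi|^2,\qquad
\|\varphi\|_{L^{2n/(n-2)}}^2\le C\int|\nabla\varphi|^2 .
\end{equation}
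Since the second fundamental form $A$ is trace free, the Gauss equation gives
\begin{equation}\label{eq:gauss}
\Ric\ge-\tfrac{n-1}{n}|A|^2 .
\end{equation}
Suppose that $\Sigma$ lies in $\MM(\Theta)$ or is of class (S), and let $\Omega$ be open. Then each component of $\reg\Sigma\cap\Omega$, taken with multiplicity one, is a stationary varifold in $\Omega$. This follows from the usual cutoff argument, since $\HH^{n-1}(\sing\Sigma)=0$ and the area ratios are locally bounded.

\begin{definition}\label{def:conv}
Closed sets $\Sigma_i$ \emph{converge} to $H$ if they converge locally in the Hausdorff distance and, in addition, each point of $\reg H$ has a neighborhood in which $\Sigma_i$ is, for large $i$, a finite union of disjoint normal graphs over $H$ of functions tending to zero in $C^1$. These graphs are the \emph{sheets}.
\end{definition}

\begin{remark}[Lifting]\label{rem:lift}
Let $\Sigma_i\to H$ and let $K\subset\reg H$ be compact. Fix an open set $W$ with $K\subset W\Subset\reg H$ and a thin normal tube $T$ over $W$. For large $i$, the nearest point projection $\Pi:\Sigma_i\cap T\to W$ is a finite covering, and $\Pi-\mathrm{id}\to0$ uniformly. Hence paths and homotopies in $K$ lift to nearby paths and homotopies in $\reg\Sigma_i$.
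\end{remark}

The next statement summarizes the compactness and regularity theorems of Schoen--Simon \cite{SS} for stable hypersurfaces, and those of \cite{Alm,Bo,Tam} for almost minimizers.

\begin{theorem}\label{thm:cpt}
\begin{enumerate}
\item Every $H\in\MM(\Theta)$ satisfies $\dim\sing H\le n-7$. A sequence in $\MM(\Theta)$ whose members meet a fixed ball has a subsequence which converges to an element of $\MM(\Theta)$, and the sheets converge smoothly.
\item Let $\Sigma$ be of class {\rm(S)} or {\rm(A)}, and use normal coordinates centered at $p\in\Sigma$. There is $\Theta$ such that, whenever $x_i\in\Sigma$, $x_i\to0$ and $r_i\to0$, a subsequence of $(\Sigma-x_i)/r_i$ converges to some $H\in\MM(\Theta)$. If $x_i=0$ for all $i$, then $H$ is a cone. In class {\rm(A)} there is exactly one sheet.
\end{enumerate}
\end{theorem}

We also need Ilmanen's maximum principle.

\begin{theorem}[{\cite[Theorem A]{Il}}]\label{thm:ilm}
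If the supports of two stationary integral $n$-varifolds in a Riemannian $(n+1)$-manifold intersect in a set of zero $\HH^{n-2}$ measure, then they are disjoint.
\end{theorem}

\subsection{The regularity scale}
For $H\in\MM(\Theta)$ and $x\in\reg H$, put
\[
r_H(x)=\sup\{r>0:\ B_r(x)\cap\sing H=\emptyset,\ \ |A|\le1/r\text{ on }H\cap B_r(x)\},
\]
and put $r_H=0$ on $\sing H$. This function is $1$-Lipschitz, unless $H$ is a union of parallel hyperplanes. In that case $r_H\equiv\infty$, and the results of this subsection and of Section 3 are trivial. We write $D_s(x)$ for intrinsic balls in $\reg H$. The curvature bound gives $\mu(D_s(x))\ge cs^n$ for $s\le r_H(x)$.

The following is a weak form of the estimates proved for minimizers by Cheeger--Naber \cite{CN}. We include the standard covering argument.

\begin{lemma}\label{lem:thin}
For all $H\in\MM(\Theta)$, $x\in\R^{n+1}$ and $t,R>0$,
\[
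\mu\big(\{r_H\le t\}\cap B_R(x)\big)\le Ct^5R^{n-5}.
\]
\end{lemma}

\begin{proof}
We claim that there is $\tau=\tau(n,\Theta)>0$ such that $\{r_H\le\tau\}\cap\overline B_1$ can always be covered by finitely many balls whose radii satisfy $\sum r_j^{n-5}\le1/2$. Otherwise, take counterexamples $H_i$ for $\tau=1/i$ and pass to a limit $H$. The compact set $\sing H\cap\overline B_1$ is $\HH^{n-5}$-null, so it has such a cover. By smooth convergence, $r_{H_i}$ is bounded away from zero on the rest of $H_i\cap\overline B_1$ for large $i$. This is a contradiction.

Now start from $B_R(x)$. Whenever a ball has radius at least $t/\tau$, replace it by the family given by the rescaled claim. Radii decrease geometrically, so the process ends. It yields a cover of $\{r_H\le t\}\cap B_R(x)$ with $r_j<t/\tau$ and $\sum r_j^{n-5}\le R^{n-5}$. The measure of this set is therefore at most $\Theta\sum r_j^n\le\Theta(t/\tau)^5R^{n-5}$.
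\end{proof}

We shall use the cutoff functions $\zeta_t=\min\{1,(r_H/t-1)_+\}$. They vanish on $\{r_H\le t\}$, equal $1$ on $\{r_H\ge2t\}$, and satisfy
\begin{equation}\label{eq:cut}
\int_{H\cap B_4}|\nabla\zeta_t|^2\le Ct^3 .
\end{equation}

\begin{lemma}\label{lem:escape}
There is $\sigma_0=\sigma_0(n,\Theta)\in(0,1)$ such that, for every $H\in\MM(\Theta)$, each $x\in\reg H$ can be joined in $\reg H\cap B_1(x)$ to a point where $r_H>\sigma_0$.
\end{lemma}

\begin{proof}
The component of $\reg H\cap B_1(x)$ through $x$ is stationary. By monotonicity its area is at least that of the unit $n$-ball. By Lemma \ref{lem:thin} it is not contained in $\{r_H\le\sigma_0\}$ if $\sigma_0$ is small.
\end{proof}

\subsection{Approximation of loops}
The next lemma lets us work with loops in the regular part only. Homotopies are built by successive approximation in a similar way in the work of Pan--Wei \cite{PW} on Ricci limit spaces.

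\begin{lemma}\label{lem:top}
Let $R$ be a dense subset of a metric space $X$. Assume that for all $x\in X$ and $\eps>0$ there is $\delta>0$ such that
\begin{enumerate}
\item any two points of $R\cap B_\delta(x)$ are joined by a path in $R\cap B_\eps(x)$;
\item every loop in $R\cap B_\delta(x)$ is contractible in $B_\eps(x)$.
\end{enumerate}
Then $X$ is locally path connected. Moreover, for every $\eps>0$, each loop $\gamma$ in $X$ is homotopic to a loop in $R$ by a homotopy $h$ with $d(h(t,s),\gamma(t))<\eps$ for all $t,s$.
\end{lemma}

\begin{proof}
Given $x$, take points of $R$ converging to $x$ and join consecutive ones by (1), using paths which shrink to $x$. This produces arbitrarily small paths from $x$ to $R$. Together with (1), it shows that $X$ is locally path connected.

By compactness, one number $\delta=\delta(\eps)\le\eps$ works at all points of $\gamma$. For $m\ge1$ put $\eps_m=2^{-m}\eps$ and $a_m=\delta(\eps_m)$, and choose a decreasing positive sequence $b_m\le\delta(a_m/2)$. By density and (1), applied to a fine subdivision of $\gamma$, there are loops $\gamma_m$ in $R$ with $d(\gamma_m(t),\gamma(t))<b_m$ for all $t$.

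Subdivide the circle at points $t_j$ so that each arc of $\gamma$ has diameter less than $a_m/2$. Join $\gamma_m(t_j)$ to $\gamma_{m+1}(t_j)$ in $R\cap B_{a_m/2}(\gamma(t_j))$. Each resulting quadrilateral lies in some $R\cap B_{a_m}(\gamma(t_j))$, so it can be filled in $B_{\eps_m}(\gamma(t_j))$. We obtain a homotopy $h_m$ from $\gamma_m$ to $\gamma_{m+1}$ with $d(h_m(t,s),\gamma(t))<2\eps_m$. The infinite concatenation of the $h_m$ extends continuously by $\gamma$.
\end{proof}

\section{Paths in an entire stable hypersurface can be moved to the thick part}

This section is devoted to the following theorem. The point is that $\eps$ depends neither on the length of the path nor on how close it comes to the singular set.

\begin{theorem}\label{thm:push}
For every $\sigma\in(0,1)$ there is $\eps=\eps(n,\Theta,\sigma)\in(0,\sigma)$ with the following property. Let $H\in\MM(\Theta)$, and let $\gamma$ be a path in $\reg H\cap B_1$ with endpoints in $\{r_H\ge\sigma\}$. Then $\gamma$ is homotopic in $\reg H\cap B_4$, with fixed endpoints, to a path in $\{r_H>\eps\}$.
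\end{theorem}

\begin{remark}
Combining the Bochner formula with stability goes back to Schoen--Yau \cite{SY}. Cao--Shen--Zhu \cite{CSZ} used this, together with the Michael--Simon inequality, to show that a complete smooth stable minimal hypersurface in $\R^{n+1}$ has one end. Theorem \ref{thm:push} is a local and quantitative relative of their result: it excludes thin necks in a covering space. The covering space has no area bounds, so we use an equivariant map into a Hilbert space, a device familiar from \cite{KS}. All integrals are then taken on $H$ itself.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:push}]
Let $\eps\le\sigma/4$, to be fixed later. Let $U$ be the component of $\reg H\cap B_4$ which contains $\gamma$, and let $\pi:\tilde U\to U$ be its universal cover, with deck group $\Gamma$. Let $\{T_j\}_{j\in J}$ be the components of $\pi^{-1}(\{r_H>\eps\})$. It suffices to show that the two endpoints of a lift $\tilde\gamma$ lie in the same $T_j$. Indeed, a path joining them in $T_j$ is homotopic to $\tilde\gamma$ in $\tilde U$, and we can project the homotopy.

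The group $\Gamma$ permutes the countable set $J$. It therefore acts orthogonally on $\ell^2(J)$, whose standard basis we denote by $e_j$. We regard $\Gamma$-invariant functions on $\tilde U$ as functions on $U$, and all integrals below are over subsets of $U$. Put $\bar r=\min\{r_H,1\}$.

\medskip
\textbf{Step 1.} \emph{The harmonic map.}
Define $v:\tilde U\to\ell^2(J)$ by $v=(\zeta_\eps\circ\pi)e_j$ on $T_j$, and $v=0$ elsewhere. This map is Lipschitz and equivariant, $|v|\le1$, and $\int_U|\nabla v|^2\le C\eps^3$ by \eqref{eq:cut}.

Consider the equivariant Lipschitz maps $\phi:\tilde U\to\ell^2(J)$ for which $|\phi|$ has compact support in $U$. By \eqref{eq:stab} and the area bound, they satisfy $\|\phi\|_{L^2(U)}\le C\|\nabla\phi\|_{L^2(U)}$. Let $\mathcal W$ be their completion in the norm $\|\nabla\phi\|_{L^2(U)}$, and let $u$ minimize $\int_U|\nabla u|^2$ in $v+\mathcal W$. Then
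\begin{equation}\label{eq:L2}
\int_U|\nabla u|^2+\int_U|u-v|^2\le C\eps^3 .
\end{equation}
The nearest point projection onto the closed unit ball is equivariant and $1$-Lipschitz, and it fixes $v$. Applying it to a minimizing sequence shows that $|u|\le1$.

Each coordinate $u_j$ is harmonic on $\tilde U$. The squares of the interior $L^2$ to $C^k$ estimates can be summed over $j$, so $u$ is a smooth $\ell^2$-valued map. Put $w=|\nabla u|$. For $x\in U\cap B_3$ we have $D_{\bar r(x)}(x)\subset U$, and $\Ric\ge-\bar r(x)^{-2}$ there. Apply the Cheng--Yau gradient estimate \cite{CY} on $\tilde U$ to the positive harmonic functions $2+\langle u,e\rangle$, where $|e|=1$. It bounds the operator norm of $du$, which has rank at most $n$. Hence
\begin{equation}\label{eq:grad}
w\le C/\bar r\qquad\text{on }U\cap B_3 .
\end{equation}

\medskip
\textbf{Step 2.} \emph{Measuring the distance from the basis vectors.}
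Fix a smooth function $\beta$ with $0\le\beta(t)\le t_+$, such that $\beta(t)=0$ for $t\le3/4$ and $\beta(t)=t$ for $t\ge7/8$. Put $F(z)=1-\sum_j\beta(z_j)$. A vector in the closed unit ball of $\ell^2(J)$ has at most one coordinate larger than $1/\sqrt2$. So on that ball $F$ is smooth and Lipschitz, and takes values in $[0,1]$. Define
\[
\psi=F(u),\qquad Z=\{x\in U:\ \sup\nolimits_j u_j\le7/8\text{ over }x\}.
\]
The set $Z$ is closed in $U$, and $\psi\ge1/8$ on $Z$. We have $\Delta\psi=-\sum_j\beta''(u_j)|\nabla u_j|^2$, which vanishes outside $Z$, and $0\le1-\psi\le|u|$. Therefore
\begin{equation}\label{eq:psi}
|\nabla\psi|\le Cw,\qquad|\Delta\psi|\le Cw^2\mathbf 1_Z,\qquad1-|u|^2\le2\psi .
\end{equation}
Since $F(v)=0$ on $\{r_H\ge2\eps\}$, Lemma \ref{lem:thin} and \eqref{eq:L2} give
\begin{equation}\label{eq:small}
\int_U\psi\le\int_UF(v)+C\int_U|u-v|\le C\eps^{3/2}.
\end{equation}
Our aim is to show that $Z\cap B_1$ is empty.

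\medskip
\textbf{Step 3.} \emph{Higher integrability.}
Fix $y\in B_2$, and for $0<t\le1$ put
\[
a(t)=t^{-n}\int_{U\cap B_t(y)}\psi .
\]
We claim that
\begin{equation}\label{eq:RH}
\|w\|^2_{L^{2n/(n-2)}(U\cap B_t(y))}\le Ct^{n-4}a(4t)\qquad\text{for }0<t\le1/4 .
\end{equation}

Let $f$ be either $\psi$ or $1-|u|^2$. Then $f$ is bounded, $\nabla f\in L^2(U)$ and $\Delta f\in L^1(U)$. If $G$ is a $C^{1,1}$ function on $\R^{n+1}$ with compact support in $B_4$, then $\zeta_sG$ has compact support in $U$, and
\[
\int\zeta_s(G\Delta f-f\Delta G)=-\int\nabla\zeta_s\cdot(G\nabla f-f\nabla G).
\]
The right side tends to zero with $s$, by \eqref{eq:cut}. Thus
\begin{equation}\label{eq:ibp}
\int_UG\Delta f=\int_Uf\Delta G .
\end{equation}
Take $f=1-|u|^2$, so that $\Delta f=-2w^2$, and let $G$ be a standard cutoff function between $B_{2t}(y)$ and $B_{4t}(y)$. Minimality gives $|\Delta G|\le Ct^{-2}$, and \eqref{eq:psi} yields
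\begin{equation}\label{eq:cacc}
\int_{U\cap B_{2t}(y)}w^2\le Ct^{n-2}a(4t).
\end{equation}

Next let $w_\delta=(w^2+\delta)^{1/2}$ for $\delta>0$. Sum the Bochner formulas for the $u_j$, and use \eqref{eq:gauss} together with $|\nabla w_\delta|\le|\nabla^2u|$. This gives $w_\delta\Delta w_\delta\ge-\frac{n-1}n|A|^2w_\delta^2$. If $\varphi$ is Lipschitz with compact support in $U$, stability now implies
\[
\int|\nabla(\varphi w_\delta)|^2=\int w_\delta^2|\nabla\varphi|^2-\int\varphi^2w_\delta\Delta w_\delta
\le\int w_\delta^2|\nabla\varphi|^2+\frac{n-1}n\int|\nabla(\varphi w_\delta)|^2 .
\]
We absorb the last term, apply the Michael--Simon inequality and let $\delta\to0$, obtaining
\[
\|\varphi w\|^2_{L^{2n/(n-2)}}\le C\int w^2|\nabla\varphi|^2 .
\]
Choose $\varphi=\chi\zeta_s$, where $\chi$ is a cutoff function between $B_t(y)$ and $B_{2t}(y)$. By \eqref{eq:grad} and \eqref{eq:cut},
\[
\int\chi^2w^2|\nabla\zeta_s|^2\le Cs^{-2}s^3\longrightarrow0\qquad\text{as }s\to0.
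\]
So \eqref{eq:RH} follows from \eqref{eq:cacc}.

\medskip
\textbf{Step 4.} \emph{A linear integral inequality for $a$.}
For $0<s<t=1/4$, put $d=|x-y|$ and
\[
G(x)=\frac12\int_s^t\tau^{-n-1}(\tau^2-d^2)_+\,d\tau .
\]
This function is $C^{1,1}$ and vanishes for $d\ge t$. On $U$, minimality gives $\Delta G=t^{-n}-s^{-n}$ where $d<s$, and $\Delta G=t^{-n}-d^{-n}(1-|\nabla d|^2)$ where $s<d<t$. Hence
\[
\Delta G\le t^{-n}\mathbf 1_{B_t(y)}-s^{-n}\mathbf 1_{B_s(y)}\qquad\text{almost everywhere}.
\]
Since $\psi\ge0$, \eqref{eq:ibp} and \eqref{eq:psi} imply
\[
a(s)-a(1/4)\le-\int_UG\Delta\psi\le C\int_s^{1/4}\tau^{1-n}\Big(\int_{Z\cap B_\tau(y)}w^2\Big)d\tau .
\]
H\"older's inequality and \eqref{eq:RH} turn this into
\begin{equation}\label{eq:gron}
a(s)\le a(1/4)+\int_s^{1/4}k(\tau)a(4\tau)\,d\tau,\qquad
k(\tau)=\frac C\tau\Big(\frac{\mu(Z\cap B_\tau(y))}{\tau^n}\Big)^{2/n}.
\end{equation}

\medskip
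\textbf{Step 5.} \emph{If $\eps$ is small in terms of $n$ and $\Theta$, then $Z\cap B_1=\emptyset$.}
Suppose that $y_0\in Z\cap B_1$. We choose the center $y$ so as to control the integral of $k$. Consider the function $\Phi(z)=\bar r(z)^{1/2}-|z-y_0|$ on $Z$. On the set $\{\Phi\ge\Phi(y_0)\}$ we have $|z-y_0|<1$ and $r_H(z)\ge\Phi(y_0)^2>0$, so this set is compact. Thus $\Phi$ attains its maximum at some $y\in Z\cap B_2$. Put $\lambda=\bar r(y)\in(0,1]$. By maximality,
\[
\bar r(z)\le(\lambda^{1/2}+\tau)^2\le2\lambda+2\tau^2\qquad\text{for }z\in Z\cap B_\tau(y).
\]
If $\lambda\le\tau\le1/4$, the right side is less than $1$, so it also bounds $r_H(z)$. Lemma \ref{lem:thin} then gives
\[
\tau^{-n}\mu(Z\cap B_\tau(y))\le C(\lambda/\tau+\tau)^5 .
\]
For $\tau<\lambda$ the same inequality follows from the area bound. Consequently
\begin{equation}\label{eq:k}
\int_{\lambda/4}^{1/4}k(\tau)\,d\tau\le C\int_{\lambda/4}^{1/4}\Big(\frac\lambda\tau+\tau\Big)^{10/n}\frac{d\tau}\tau\le C,
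\end{equation}
with a constant independent of $\lambda$.

Let $m(s)=\sup_{s\le t\le1}a(t)$, which is at most $\Theta$. By \eqref{eq:small} and \eqref{eq:gron},
\[
m(s)\le C\eps^{3/2}+\int_s^{1/4}k(\tau)m(\tau)\,d\tau\qquad\text{for }0<s\le1/4.
\]
Gronwall's lemma and \eqref{eq:k} give $a(\lambda/4)\le C\eps^{3/2}$.

On the other hand $\psi(y)\ge1/8$, and $|\nabla\psi|\le C/\lambda$ on $D_{\lambda/4}(y)$ by \eqref{eq:grad} and \eqref{eq:psi}. So $\psi\ge1/16$ on $D_{c\lambda}(y)$, and $a(\lambda/4)\ge c$. This is a contradiction for small $\eps$.

\medskip
\textbf{Step 6.} \emph{Conclusion.}
By Step 5, the disjoint open sets $\{u_j>7/8\}$ cover $\pi^{-1}(U\cap B_1)$. The path $\tilde\gamma$ therefore lies in one of them, with index $j$. Let $\tilde x$ be an endpoint of $\tilde\gamma$, put $x=\pi(\tilde x)$, and let $T_{j'}$ be the component containing $\tilde x$. Since $r_H(x)\ge\sigma\ge4\eps$, we have $v=e_{j'}$ on the intrinsic ball of radius $\sigma/2$ about $\tilde x$.

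If $j'\ne j$, then $|u-v|>7/8$ at $x$. By \eqref{eq:grad} we get $|u-v|\ge1/2$ on $D_{c\sigma}(x)$, and so $\int_U|u-v|^2\ge c\sigma^n$. This contradicts \eqref{eq:L2} if $\eps$ is small in terms of $n$, $\Theta$ and $\sigma$. Hence both endpoints lie in $T_j$.
\end{proof}

In order to lift these homotopies we need to keep them in a compact set.

\begin{corollary}\label{cor:compact}
In Theorem \ref{thm:push}, fix $H$ and a compact set $K_1\subset\reg H\cap B_1$. There is a compact set $K\subset\reg H\cap B_4$ such that, for every $\gamma$ contained in $K_1$, the homotopy can be chosen inside $K$.
\end{corollary}

\begin{proof}
Let $Q\subset\reg H\cap B_1$ be a compact smooth domain, possibly disconnected, whose interior contains $K_1$. Cover the compact set $K_1\cap\{r_H\ge\sigma\}$ by finitely many discs in $Q\cap\{r_H>\eps\}$ centered at points $q_a$ of that set. The groupoid of homotopy classes of paths in $Q$ between the $q_a$ is finitely generated. Apply Theorem \ref{thm:push} to each of finitely many generators, and let $K$ be the union of $Q$ and the images of these homotopies. Any $\gamma$ as in the statement is homotopic in $Q$ to a word in the generators, preceded and followed by paths in the discs. The claim follows.
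\end{proof}

\section{Singular minimal hypersurfaces are locally simply connected}

We now prove Theorem \ref{thm:main}. Let $\Sigma$ be of class (S) or (A) and let $p\in\Sigma$. We identify a neighborhood of $p$ with a ball $\Omega\subset\R^{n+1}$ by normal coordinates, so that $p=0$. Balls and angles are Euclidean; balls centered at $0$ are also geodesic balls. Let $\Theta$ be given by Theorem \ref{thm:cpt}.

An almost minimizer need not be $C^2$, so we measure its regularity with tangent planes. Fix a small angle $\eta=\eta(n,\Theta)$, specified in Lemma \ref{lem:compare}. For $x\in\reg\Sigma\cap\Omega$, let $\rho(x)>0$ be the supremum of the radii $r$ such that $B_r(x)\subset\Omega\setminus\sing\Sigma$ and any two tangent planes of $\Sigma\cap B_r(x)$ make an angle at most $\eta$. Put $\rho=0$ on $\sing\Sigma$. The main step is the following.

\begin{theorem}\label{thm:thicken}
There are $L=L(n,\Theta)\ge1$ and $r_*>0$ such that, for $0<s\le r_*$, every loop $\gamma$ in $\reg\Sigma\cap B_{r_*}$ is freely homotopic to a loop in $\{\rho\ge s\}$. The homotopy takes place in $\reg\Sigma$, within distance $Ls$ of the image of $\gamma$.
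\end{theorem}

We first compare the two scales. For a blow-up sequence $\Sigma_i=(\Sigma-x_i)/r_i\to H$ as in Theorem \ref{thm:cpt}, write $\rho_i(z)=\rho(x_i+r_iz)/r_i$.

\begin{lemma}\label{lem:compare}
There are $\eta,\kappa\in(0,1)$, depending only on $n$ and $\Theta$, such that for every blow-up sequence and all $z_i\in\Sigma_i$ converging to $z\in H$,
\[
\liminf\rho_i(z_i)\ge\kappa\,r_H(z),\qquad r_H(z)\ge\kappa\limsup\rho_i(z_i).
\]
\end{lemma}

\begin{proof}
We claim that, for $\eta$ and $\kappa$ small, the following holds. If $0\in H\in\MM(\Theta)$ and the tangent planes of $\reg H\cap B_1$ make angles at most $\eta$ with each other, then $r_H(0)\ge\kappa$. Otherwise, take counterexamples $H_i$ with $\eta=\kappa=1/i$ and pass to a limit $H$. All tangent planes of $\reg H\cap B_1$ are parallel. Each component of this set is stationary and lies in a hyperplane, so by the constancy theorem its closure in $B_1$ is a full disc. Only finitely many of these parallel discs meet $B_{1/2}$. Hence $0\in\reg H$, and smooth convergence contradicts $r_{H_i}(0)\to0$. The second inequality follows by rescaling the claim, since the angle bound passes to the regular part of the limit.

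For the first inequality, let $0<t<r_H(z)$. If $\kappa$ is small in terms of $\eta$, the tangent planes of $H\cap B_{2\kappa t}(z)$ make angles at most $\eta/2$ with each other. Indeed, since $|A|\le1/t$, a larger angle would force two discs of $H$ to cross. The inequality now follows from the $C^1$ convergence of the sheets.
\end{proof}

Put $\sigma_1=\kappa\sigma_0$, with $\sigma_0$ from Lemma \ref{lem:escape}. In the next lemma it is essential that $\sigma_1$ and $\eps_1$ do not depend on $\tau$ or $\tau'$.

\begin{lemma}\label{lem:transfer}
There is $\eps_1=\eps_1(n,\Theta)\in(0,1)$ such that the following hold.
\begin{enumerate}
\item For every $\tau>0$ there are $\tau'\in(0,\tau]$ and $r_1>0$ with this property. If $x\in\Sigma\cap B_{r_1}$, $0<r\le r_1$ and $\rho(x)\ge\tau r$, then $x$ is joined in $B_r(x)\cap\{\rho\ge\tau'r\}$ to a point of $\{\rho\ge\sigma_1r\}$.
\item For every $\tau'>0$ there is $r_1>0$ with this property. If $x\in\Sigma\cap B_{r_1}$ and $0<r\le r_1$, then every path in $B_{2r}(x)\cap\{\rho\ge\tau'r\}$ with endpoints in $\{\rho\ge\sigma_1r\}$ is homotopic in $\reg\Sigma\cap B_{12r}(x)$, with fixed endpoints, to a path in $\{\rho\ge\eps_1r\}$.
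\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the statement fails at $(x_i,r_i)$ for $\tau'=r_1=1/i$, and pass to a blow-up limit $H$. By Lemma \ref{lem:compare}, $r_H(0)\ge\kappa\tau$, so $0\in\reg H$. Lemma \ref{lem:escape} gives a path in $\reg H\cap B_1$ from $0$ to $\{r_H>\sigma_0\}$. Lift it to $\Sigma_i$, starting at $0$, by Remark \ref{rem:lift}. For large $i$ the lift lies in $B_1$. By Lemma \ref{lem:compare}, $\rho_i$ has a positive lower bound along it which is independent of $i$, and $\rho_i\ge\sigma_1$ at its endpoint. This is a contradiction.

(2) We use Theorem \ref{thm:push} rescaled by the factor $3$. It gives $\eps=\eps(n,\Theta)\in(0,1)$ such that every path in $\reg H\cap B_3$ with endpoints in $\{r_H\ge\kappa\sigma_1/2\}$ can be moved into $\{r_H>\eps\}$ within $\reg H\cap B_{12}$. Put $\eps_1=\kappa\eps/2$.

Suppose that the statement fails for $r_1=1/i$. We obtain a blow-up sequence $\Sigma_i\to H$ and rescaled counterexamples $\gamma_i\subset\Sigma_i$. By Lemma \ref{lem:compare}, every limit of points of the $\gamma_i$ lies in $\overline B_2\cap\{r_H\ge\kappa\tau'\}$. Thus, for large $i$, the projected path $\Pi\circ\gamma_i$ is defined and lies in the compact set
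\[
K_1=\overline B_{5/2}\cap\{r_H\ge\kappa\tau'/2\}.
\]
For the same reason its endpoints lie in $\{r_H\ge\kappa\sigma_1/2\}$. By Corollary \ref{cor:compact}, all these paths can be moved into $\{r_H>\eps\}$ inside one compact set $K\subset\reg H\cap B_{12}$. For large $i$ the homotopy lifts to a homotopy of $\gamma_i$ in $\reg\Sigma_i\cap B_{12}$ with fixed endpoints. By Lemma \ref{lem:compare} and the compactness of $K$, the final path lies in $\{\rho_i\ge\eps_1\}$ for large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thicken}]
Put $\tau=\eps_1/2$. Take $\tau'$ from Lemma \ref{lem:transfer}(1), and take $r_1$ small enough for both parts of that lemma.

Suppose first that $\gamma$ lies in $B_{r_1}\cap\{\rho\ge\tau r\}$ for some $r\le r_1$. Divide it into arcs $\gamma_j$ of diameter less than $r$, running from $x_{j-1}$ to $x_j$, with cyclic indices. Let $\alpha_j$ be the path from $x_j$ given by part (1). The loop $\gamma$ is freely homotopic to the product of the paths $\alpha_{j-1}^{-1}\gamma_j\alpha_j$, and part (2) applies to each of them with $x=x_j$. Hence $\gamma$ is homotopic in $\reg\Sigma$, within distance $12r$ of its image, to a loop in $\{\rho\ge2\tau r\}$.

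An arbitrary loop in $\reg\Sigma\cap B_{r_*}$ lies in $\{\rho\ge2^{-m}s\}$ for some $m\ge1$, by compactness. Apply the preceding step successively with
\[
r=2^{-m}s/\tau,\quad2^{1-m}s/\tau,\quad\dots,\quad s/(2\tau).
\]
The last loop lies in $\{\rho\ge s\}$, and the distances add up to at most $Ls$, where $L=12/\tau$. All the steps are allowed if $(1+L)r_*\le r_1$.
\end{proof}

We can now verify the two hypotheses of Lemma \ref{lem:top}. The first is known, see \cite{BG,Il,Lo}; we give the short proof in our setting.

\begin{lemma}\label{lem:conn}
For every ball $B_R\subset\Omega$ there is $r>0$ such that any two points of $\reg\Sigma\cap B_r$ are joined in $\reg\Sigma\cap B_R$.
\end{lemma}

\begin{proof}
In class (S), the components of $\reg\Sigma\cap B_R$ are stationary. By monotonicity, only finitely many of them meet $B_{R/2}$. Their closures in $B_R$ can intersect only in $\sing\Sigma$, so they are disjoint by Theorem \ref{thm:ilm}. Hence a small ball about $0$ meets only one component.

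In class (A), suppose that the claim fails for pairs of points in $B_{r_i}$, where $r_i\to0$. Theorem \ref{thm:thicken}, applied to constant loops with $s=r_i/L$, joins these points in $\reg\Sigma\cap B_{2r_i}$ to points where $\rho\ge r_i/L$. After rescaling by $r_i$ and passing to a subsequence, the new points converge to two regular points of a tangent cone $H$. Each component of $\reg H$ is a stationary cone with $0$ in its closure, so $\reg H$ is connected by Theorem \ref{thm:ilm}. Choose a connected open set $W\Subset\reg H$ containing both limit points. As there is only one sheet, the covering of $W$ in Remark \ref{rem:lift} is a homeomorphism. So for large $i$ the two points are joined in $\reg\Sigma\cap B_R$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:contract}
For every $\delta\in(0,1)$ there is $r_0>0$ such that, for $r\le r_0$, every loop in $\reg\Sigma\cap B_r$ is contractible in $\Sigma\cap B_{(1+\delta)r}$.
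\end{lemma}

\begin{proof}
We claim that, for all small $r$, every loop in $\reg\Sigma\cap B_r$ is freely homotopic in $\reg\Sigma\cap B_{(1+\delta)r}$ to a loop in $B_{r/2}$. Suppose that this fails along a sequence $r_i\to0$. We may assume that $\Sigma_i=\Sigma/r_i$ converges to a cone $H$. Apply Theorem \ref{thm:thicken} with $s=\delta r_i/(2L)$ and rescale. This moves the counterexamples, within $\reg\Sigma_i\cap B_{1+\delta/2}$, to loops $\gamma_i$ in $\{\rho_i\ge\delta/(2L)\}$.

By Lemma \ref{lem:compare}, for large $i$ the loops $\Pi\circ\gamma_i$ lie in one compact set $K_1\subset\reg H\cap B_{1+\delta}$. Since $H$ is a cone, the set $K=\bigcup_{1/4\le t\le1}tK_1$ is also a compact subset of $\reg H\cap B_{1+\delta}$. Lift the homotopy $t\,(\Pi\circ\gamma_i)$, with $t$ decreasing from $1$ to $1/4$. For large $i$ the lift stays in $\reg\Sigma_i\cap B_{1+\delta}$, and it ends in $B_{1/2}$ because $(1+\delta)/4<1/2$. This contradiction proves the claim.

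Now apply the claim at the radii $r,r/2,r/4,\dots$, and place the homotopies on concentric annuli which exhaust a punctured disc. The homotopy at radius $2^{-m}r$ lies in $B_{2^{-m}(1+\delta)r}$. The resulting map therefore extends continuously to the center of the disc, with value $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:conn} and \ref{lem:contract} hold at every point of $\Sigma$. So Lemma \ref{lem:top} applies with $X=\Sigma$ and $R=\reg\Sigma$. It shows that $\Sigma$ is locally path connected, and that every loop in $\Sigma\cap B_r(p)$ is homotopic, within that set, to a loop in $\reg\Sigma$. Lemma \ref{lem:contract} completes the proof.
\end{proof}

\subsection{Applications to the fundamental group}

\begin{proof}[Proof of Corollary \ref{cor:pi1}]
The space $\Sigma$ is connected, locally path connected and semi-locally simply connected, so it has a simply connected cover. By Lemma \ref{lem:conn}, $\reg\Sigma$ is connected. Take a loop based at a regular point and apply Lemma \ref{lem:top}, with $\eps$ so small that the track of the base point stays in $\reg\Sigma$. This shows that $\pi_1(\reg\Sigma)\to\pi_1(\Sigma)$ is onto. Finally, a compact, connected, locally path connected and semi-locally simply connected metric space has finitely presented fundamental group, see \cite[Section 7]{CC}.
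\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Only the points $p\in\Sigma=\partial E$ need attention. By Theorem \ref{thm:main} we may use the Kuratowski--Dugundji extension theorem \cite[Chapter V]{Hu}, which gives the following. For each small $R>0$ there is $r\in(0,R)$ such that every continuous map from a closed subset of the $2$-disc into $\Sigma\cap B_r(p)$ extends to a map of the disc into $\Sigma\cap B_R(p)$.

A loop in $\overline E\cap B_r(p)$ bounds a disc $f$ in the ambient ball $B_r(p)$. Let $g$ be such an extension of the restriction of $f$ to $f^{-1}(\Sigma)$. The map which equals $f$ on $f^{-1}(\overline E)$ and $g$ on $f^{-1}(N\setminus E)$ is continuous, and it contracts the loop in $\overline E\cap B_R(p)$. The same argument with an interval in place of the disc gives local path connectedness. Boundaries of isoperimetric regions in closed manifolds are of class (A), so the last assertion follows as in Corollary \ref{cor:pi1}.
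\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The homomorphism is constructed as for Gromov--Hausdorff limits, see \cite{Tu}. By Theorem \ref{thm:main} and compactness, there is $a>0$ such that loops in $\Sigma$ of diameter less than $a$ are contractible in $\Sigma$. There is also $b\in(0,a/4)$ such that points of $\Sigma$ at distance less than $3b$ are joined in $\Sigma$ by a path of diameter less than $a/4$.

Let $V$ be the $b$-neighborhood of $\Sigma$ in $N$. Divide a loop in $V$ into arcs of diameter less than $b$. Replace each vertex by a point of $\Sigma$ at distance less than $b$, and join consecutive points by paths as above. Doing the same on a finely triangulated homotopy shows that this defines a homomorphism $\pi_1(V)\to\pi_1(\Sigma)$. It is a left inverse of the map induced by inclusion. For large $i$ we have $\Sigma_i\subset V$, and we obtain $\pi_1(\Sigma_i)\to\pi_1(\Sigma)$.

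By Corollary \ref{cor:pi1} there is a connected open set $W\Subset\reg\Sigma$ such that $\pi_1(W)\to\pi_1(\Sigma)$ is onto. For large $i$, a connected open subset of $\Sigma_i$ covers $W$ with degree at most $m$. The covering map is homotopic in $V$ to the inclusion. So the image of $\pi_1(\Sigma_i)$ has index at most $m$.
\end{proof}

\subsection{Sharpness}\label{ss:sharp}
Consider the examples of Simon \cite{Si23}, with factors $\R^6\times\R^2\times\R$ and with $K=\{0\}\cup\{1/j:j\ge1\}$. They give a stable minimal hypersurface, for a smooth metric on $\R^9$, of the form
\[
\Sigma=\{(x,\xi,y)\in\R^6\times\R^2\times\R:\ |\xi|=f(x,y)\}.
\]
Here $f\ge0$ is continuous and vanishes exactly on $\{0\}\times K$, and $\sing\Sigma=\{0\}\times\{0\}\times K$. The map $(x,\xi,y)\mapsto(0,f(0,y)\xi/|\xi|,y)$ extends continuously to a retraction of $\Sigma$ onto $\Sigma\cap\{x=0\}$. The part of this slice over $[1/(j+1),1/j]$ is a $2$-sphere, and it is in turn a retract of the slice. These spheres are thus essential in $\Sigma$, and they shrink to the origin. So Theorem \ref{thm:main} has no analogue for $\pi_2$ in class (S).

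In higher codimension, Liu \cite{Liu21} constructed area-minimizing currents, for smooth metrics, whose supports are locally two smooth sheets meeting exactly along a prescribed compact set. Take this set to be $K$. Travel from $1/j$ to $1/(j+1)$ in one sheet and return in the other. This loop passes once between the two sheets at the isolated double point $1/j$, so it is nonzero in the first homology of the support. These loops shrink to a point. Thus Theorem \ref{thm:main} is special to codimension one.

\end{document}
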